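\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cc}{\mathcal{C}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Macroscopic Vortex Lines\\ in Complex Random Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dimension three, the phase singularities of a complex wave form curves, called vortex lines. Simulations have long indicated that the vortex lines of a random wave are not confined to any scale. We prove this for Berry's monochromatic model: the largest vortex line in a cube of side $R$ has diameter of order $R$, and the shell $\{s\le|x|\le2s\}$ is crossed with probability bounded below, uniformly for large $s$. Vortex lines of macroscopic size also occur in random spherical harmonics on $S^3$ and in smoothed monochromatic waves on every closed three-manifold. For complex arithmetic random waves on $\T^3$ we find lines that extend over a power of the energy, in units of the wavelength. The same argument shows that symmetric tricolor percolation is in the extended phase, which answers a question of Sheffield and Yadin. The proofs rest on a deterministic obstruction: if a wave is a sum of thin beams, one can multiply the beams by cube roots of unity so as to produce a long vortex line. The existence of infinite lines is not established.
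\end{abstract}

\section{Introduction}

\subsection{Overview and main results}

Let $F$ be a smooth complex-valued function on a three-dimensional manifold. The phase of $F$ is undefined on $F^{-1}(0)$, and for generic $F$ this set is a disjoint union of smooth curves, the {\bf vortex lines} of $F$. Much is known about the {\it amount} of phase singularities in a random wave. Dalmao, Nourdin, Peccati and Rossi \cite{DNPR} determined the variance and the limit law of their number on the two-torus, and the total vortex length in dimension three is studied in \cite{DEL,No}. Such additive quantities do not reveal whether the zero set consists of small loops or contains lines that travel across the whole sample. This paper addresses that question.

Call a centered complex Gaussian field {\bf circular} if its law is invariant under multiplication by $e^{i\theta}$, $\theta\in\R$. Let $\Sigma\subset\R^3$ be a smooth embedded surface with area measure $\sigma$. Let $A\in C_c^\infty(\Sigma)$ be real, with $\int A^2d\sigma=1$ and support not contained in a plane. Our main object is the stationary circular Gaussian field $\Psi$ on $\R^3$ with covariance
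\begin{equation}\label{e:cov}
\E\big[\Psi(x)\overline{\Psi(y)}\big]=\int_\Sigma e^{i\langle x-y,\xi\rangle}A(\xi)^2\,\sigma(d\xi).
\end{equation}
When $\Sigma=S^2$ and $A$ is constant, this is {\bf Berry's complex random wave} \cite{BD}, which solves $\Delta\Psi+\Psi=0$ and has covariance $\sin|x-y|/|x-y|$. When $\Sigma$ is a paraboloid, $\Psi$ is a paraxial speckle field. It can then also be read as a planar Schr\"odinger wave, whose phase singularities have the vortex lines as their trajectories.

We also consider three compact models. Below, the $v_j$ and $v_\xi$ are independent circular Gaussian variables of variance one.
\begin{itemize}
\item[--] The {\bf random spherical harmonic} of degree $\ell$ on $S^3$ is $Y_\ell=\sum_jv_j\phi_j$. Here $(\phi_j)$ is an orthonormal basis of the harmonics of degree $\ell$, with the $L^2$ norm scaled so that $\E|Y_\ell(x)|^2=1$.
\item[--] Let $M$ be a closed Riemannian three-manifold, with a real orthonormal basis of eigenfunctions $\Delta\phi_j=-\lambda_j^2\phi_j$. Fix a real, nowhere vanishing Schwartz function $\chi$ whose Fourier transform has compact support. The {\bf smoothed monochromatic wave} is $f_\lambda=\sum_j\chi(\lambda_j-\lambda)v_j\phi_j$.
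\item[--] For $n\not\equiv0,4,7\pmod8$, put $\Lambda_n=\{\xi\in\Z^3:|\xi|^2=n\}$. The {\bf complex arithmetic random wave} on $\T^3=\R^3/\Z^3$ is
$$\Theta_n(x)=|\Lambda_n|^{-1/2}\sum_{\xi\in\Lambda_n}v_\xi\, e^{2\pi i\langle\xi,x\rangle}.$$
\end{itemize}
Zero is almost surely a regular value of $\Psi$, and of the other fields once the parameter is large (see \cite[Chapter 6]{AW}).

\medskip
\noindent{\it Some conventions.} For a compact set $K$, we write $D(F,K)$ for the largest diameter of a connected component of $F^{-1}(0)\cap K$, and set $D(F,K)=0$ if there are no zeros. This quantity is upper semicontinuous in $F$, hence measurable. We write $\mathcal L(s)$ for the expected length, per unit volume, of those vortex lines of $\Psi$ whose diameter lies in $[s,\infty]$. The total density $\mathcal L(0)$ is finite by the Kac--Rice formula. Unless stated otherwise, cubes are closed and parallel to the axes.

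\begin{theorem}\label{t:main}
There is an absolute constant $c>0$ for which the following holds.
\begin{enumerate}
\item {\bf (Macroscopic lines)} For every $0<\eps<c$,
$$\limsup_{R\to\infty}\ \P\big[D(\Psi,[0,R]^3)<\eps R\big]\le \exp(-c/\eps^{2}).$$
\item {\bf (Crossings at every scale)} There is $s_0=s_0(\Sigma,A)$ such that, for all $s\ge s_0$,
$$\P\big[\text{some vortex line of $\Psi$ meets both }\{|x|=s\}\text{ and }\{|x|=2s\}\big]\ge c.$$
\item {\bf (Heavy tails)} For all $s\ge s_0$, one has $\mathcal L(s)\ge c\,s^{-2}$.
\item {\bf (Closed manifolds)} Let $U$ be a closed ball of positive radius in $S^3$, respectively in $M$. There is $c'>0$, depending on $U$ (and on $M,\chi$), such that for $0<\eps<c'$
$$\limsup_{\ell\to\infty}\P\big[D(Y_\ell,U)<\eps\big]\le e^{-c'/\eps^2},\qquad
\limsup_{\lambda\to\infty}\P\big[D(f_\lambda,U)<\eps\big]\le e^{-c'/\eps^2}.$$
\item {\bf (Arithmetic waves)} There is $\beta>0$ such that $\P\big[D(\Theta_n,\T^3)\ge n^{\beta-1/2}\big]\to1$ as $n\to\infty$ with $n\not\equiv0,4,7\pmod 8$.
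\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Since $D(\Psi,[0,R]^3)\le\sqrt3R$, Part 1 identifies the order of the largest vortex line. By Part 3, the line through a point chosen according to vortex length has a diameter with infinite second moment.
\item The physics literature predicts more, namely that a positive fraction of the vortex length lies on {\it infinite} lines. We do not prove this. The theorem rules out a localized phase, but it is compatible both with infinite lines and with a critical gas of finite loops. The value of $c$ given by the proof is extremely small.
\item Part 5 gives lines of $n^\beta$ wavelengths, which is short of the size of the torus. The method needs a decomposition into beams. We have no such decomposition for $\Theta_n$ at the macroscopic scale, nor for sharp spectral windows on a general manifold.
\end{enumerate}
\end{remark}

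\subsection{Complex zeros as tricolor paths}

Divide the complex plane into three sectors of opening $2\pi/3$ and color each point of space according to the sector containing $F(x)$. Vortex lines are then the curves along which the three colors meet. The lattice version of this picture is {\bf tricolor percolation}. One tiles $\R^3$ by truncated octahedra, the Voronoi cells of the lattice $\Z^3\cup(\Z+\frac12)^3$, and colors the cells independently with probabilities $p=(p_1,p_2,p_3)$. The edges that touch all three colors form disjoint loops or infinite paths, called tricolor paths.

Sheffield and Yadin \cite{SY} say that $p$ is in the {\bf extended phase} if a cube of side $n$ meets a tricolor path of diameter at least $n$ with probability bounded below uniformly in $n$. They prove that this phase is not empty, and they ask whether it contains the symmetric point.

\begin{theorem}\label{t:tri}
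The point $p=(1/3,1/3,1/3)$ belongs to the extended phase.
\end{theorem}

\subsection{More about related work}

\underline{\it Local statistics.} The mean density of vortex lines and their local geometry were computed by Berry and Dennis \cite{BD}. Fluctuations of zero counts and lengths are the subject of \cite{DNPR,NPR,DEL,No}; see \cite{GPS,ST} for recent work on functionals of this type. The tools used there, Kac--Rice formulae and Wiener chaos, apply to integrals of local quantities and give no direct access to connectivity.

\medskip
\noindent\underline{\it Vortex tangles in physics.} Vachaspati and Vilenkin \cite{VV} introduced a three-valued random phase model for cosmic strings, and observed numerically that most of the length lies on strings that span the sample. Similar behavior was reported for optical speckle in \cite{ODFP}. Taylor and Dennis \cite{TD} found very long knotted vortices in random eigenfunctions on $\T^3$ and $S^3$. Nahum and Chalker \cite{NC} proposed a field theory for these phenomena. The closest rigorous work we know is \cite{SY}. To our knowledge, no lower bound uniform in the scale was available for any of the models above.

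\medskip
\noindent\underline{\it Percolation of nodal sets.} For real fields with positive, rapidly decaying correlations, planar crossing estimates are due to Beffara and Gayet \cite{BG}, and unbounded nodal hypersurfaces in dimension at least three were constructed in \cite{DRRV}. Muirhead, Rivera and Vanneuville \cite{MRV} treat nonzero levels of the real random plane wave. These works use planar duality and the monotonicity of excursion sets. Neither is available for vortex lines, which an arbitrarily small perturbation can reconnect. Moreover, a monochromatic wave is determined by its values on any open set, so there is no spatial independence.

\medskip
\noindent\underline{\it Origin of the method.} The idea that small vortex loops allow one to define a real-valued phase is familiar from the physics of superfluids. The normalization of these phases under local changes resembles the rigidity of local cocycles over higher-dimensional shifts \cite{Sc}, and the final contradiction is of Borsuk--Ulam type \cite{Do}. Decompositions into beams are standard in semiclassical analysis \cite{Zw}, and Lemma \ref{l:stab} is a stability statement in the spirit of \cite{NS}. What we add is Proposition \ref{p:obs}, which turns an exact symmetry of the beams into a long vortex line.

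\subsection{Short plan of the paper}

Section \ref{s:pre} fixes the combinatorial setting and recalls the results we quote. Section \ref{s:structure} reduces Theorem \ref{t:main} to three propositions, which are proved in Sections \ref{s:obs}, \ref{s:lines} and \ref{s:beams}. Both theorems are deduced in Section \ref{s:end}. Section \ref{s:tech} contains the proof of the stability lemma.

\section{Some preliminary results}\label{s:pre}

\subsection{Colorings and strings}\label{ss:strings}

Triangulate $\R^3$ by the tetrahedra with vertices
$$x,\quad x+e_i,\quad x+e_i+e_j,\quad x+e_1+e_2+e_3\qquad(x\in\Z^3,\ i\ne j).$$
A {\bf box} is a product of three nondegenerate compact intervals with integer endpoints. It is a contractible subcomplex with simply connected boundary. Cochains take integer values, and $d$ denotes the coboundary. In this subsection and in Section \ref{s:obs}, distances refer to the supremum norm.

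A {\bf coloring} of a box $\Cc$ is a map $q:\Cc\cap\Z^3\to\Z/3\Z$. For an oriented edge $(x,y)$, let $\theta_q(x,y)$ be the element of $\{-1,0,1\}$ congruent to $q(y)-q(x)$. The $2$-cochain $v_q:=\frac13d\theta_q$ is closed and integer-valued. It is nonzero exactly on the triangles whose vertices carry all three colors.

Declare two such triangles adjacent if they are faces of one tetrahedron. The connected classes are the {\bf strings} of $q$. The union of the triangles of a string $\tau$ is connected, and its diameter is the {\bf size} of $\tau$. Let $B_\tau$ be the smallest box containing all points within distance $1$ of this union. Let $v_\tau$ be the cochain equal to $v_q$ on $\tau$ and to zero on all other triangles of $\R^3$.

\begin{lemma}\label{l:fill}
If $B_\tau\subset\Cc$, there is a $1$-cochain $b$ with $db=v_\tau$ that vanishes on all edges not contained in $B_\tau$.
\end{lemma}
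\begin{proof}
A tetrahedron with a face in $\tau$ lies in $B_\tau$, and all its three-colored faces belong to $\tau$. Hence $dv_\tau=0$, and $v_\tau=db_0$ on $B_\tau$ for some $b_0$. Since $v_\tau$ vanishes on $\partial B_\tau$, we have $b_0=dg$ on $\partial B_\tau$ for a function $g$ on the boundary vertices. Extend $g$ by zero to the interior vertices. Then $b_0-dg$ vanishes on $\partial B_\tau$, and its extension by zero has the required properties.
\end{proof}

We fix one such cochain $b[v_\tau]$, chosen as a function of $v_\tau$ alone.

\subsection{Beams}

\begin{definition}
Let $\Gamma\ge1$ and $0<\rho<1$. A set $S\subset\R^3$ is a {\bf $(\Gamma,\rho)$-beam} if, whenever $\rho\le t\le u\le1$, the part of $S$ in any cube of side $u$ can be covered by at most $\Gamma u/t$ cubes of side $t$.
\end{definition}

The $\rho$-neighborhood of a straight line is a $(\Gamma,\rho)$-beam with an absolute $\Gamma$. From now on, $Q:=[0,1]^3$.

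\begin{lemma}\label{l:geo}
Let $p$ be a smooth embedding of $Q$ in a closed Riemannian manifold, and let $\gamma$ be a geodesic segment of length at most $2T$. Then $\{x\in Q:{\rm dist}(p(x),\gamma)\le\rho\}$ is a $(\Gamma,\rho)$-beam, with $\Gamma$ independent of $\rho$ and $\gamma$.
\end{lemma}
\begin{proof}
Split $\gamma$ into a bounded number of minimizing segments. The points of one such segment that lie in a ball of radius $O(u)$ belong to an arc of length $O(u)$. The $\rho$-neighborhood of this arc is covered by $O(u/t)$ balls of radius $2t$. The claim follows because $p$ is bi-Lipschitz.
\end{proof}

\subsection{Three quoted results}

The first is a special case of Finner's generalized H\"older inequality.

\begin{lemma}[\bf See \cite{Fi}]\label{l:finner}
Consider finitely many independent random vectors and events $E_1,\dots,E_N$, each determined by a subfamily of the vectors. If every vector belongs to at most $J$ of the subfamilies, with $J\ge1$, then $\P[\bigcap_zE_z]\le\prod_z\P[E_z]^{1/J}$.
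\end{lemma}

The second is the local Weyl law with derivatives.

\begin{lemma}[\bf See \cite{Ho,Xu}]\label{l:weyl}
For all multi-indices $\alpha,\alpha'$, uniformly in $x\in M$, and with derivatives taken in normal coordinates at $x$,
$$\sum_{\lambda_j\le\mu}\partial^\alpha\phi_j(x)\,\partial^{\alpha'}\phi_j(x)=\frac1{(2\pi)^{3}}\int_{|\xi|\le\mu}(i\xi)^\alpha(-i\xi)^{\alpha'}d\xi+O\big(\mu^{2+|\alpha|+|\alpha'|}\big),\qquad\mu\ge1.$$
\end{lemma}

The third is the quantitative equidistribution of lattice points on spheres. Let $\mu_n$ be the uniform probability measure on $\Lambda_n/\sqrt n$, and $\mu_\infty$ the uniform probability measure on $S^2$.

\begin{lemma}[\bf See \cite{Du,GF,DS}]\label{l:duke}
There is $\beta_0\in(0,1)$ such that $|\mu_n(V)-\mu_\infty(V)|=O(n^{-\beta_0})$, uniformly over spherical caps $V$ and $n\not\equiv0,4,7\pmod8$.
\end{lemma}

\section{Structure of the proof of Theorem \ref{t:main}}\label{s:structure}

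\subsection{A topological obstruction}

The first step involves no randomness. We write $\mathbf 1=(1,\dots,1)\in(\Z/3\Z)^m$.

\begin{proposition}\label{p:obs}
Let $r\ge2$, $k\ge100$ and $m\ge1$ be integers. Divide $\Cc=[0,kr]^3$ into $k^3$ cubes of side $r$, called blocks. Let each of $T_1,\dots,T_m$ be a union of at most $k^2/1200$ blocks. Suppose that the colorings $q^a$ of $\Cc$, indexed by $a\in(\Z/3\Z)^m$, satisfy:
\begin{itemize}
\item[\rm(i)] $q^{a+\mathbf1}=q^a+1$;
\item[\rm(ii)] if $a$ and $a'$ differ only in the $i$-th coordinate, then $q^a=q^{a'}$ outside $T_i$.
\end{itemize}
Then at least one $q^a$ has a string of size larger than $r$.
\end{proposition}

We will apply this to random families in which all the $q^a$ have the same law. By the union bound, that law then gives probability at least $3^{-m}$ to the presence of a string of size larger than $r$. The bound does not depend on $r$, and this is the source of scale invariance in our results.

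\subsection{Superpositions of beams}

In the next definition, $R$ plays the role of the frequency and tends to infinity, possibly along a sequence.

\begin{definition}
A family $(F_R)$ of smooth circular Gaussian fields on $Q$ is {\bf $\Gamma$-admissible} if the following holds for large $R$.
\begin{itemize}
\item[(A1)] Uniformly in $x\in Q$, one has $\E|\partial^\alpha F_R(x)|^2=O(R^{2|\alpha|})$ for $|\alpha|\le4$, and the eigenvalues of the covariance matrix of $(F_R(x),R^{-1}\nabla F_R(x))\in\mathbb C^4$ are bounded away from zero.
\item[(A2)] For each fixed $\rho\in(0,1)$, the field $F_R$ can be coupled with finitely many independent circular Gaussian fields $G_i$ on $Q$, each vanishing outside a deterministic $(\Gamma,\rho)$-beam $S_i$, in such a way that
$$\sup_{x\in Q}\E\Big|F_R(x)-\sum_iG_i(x)\Big|^2=O_\rho(R^{-400}).$$
\end{itemize}
The fields $G_i$ need not be continuous.
\end{definition}

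\begin{proposition}\label{p:lines}
For each $\Gamma$ there is $c>0$ such that every $\Gamma$-admissible family satisfies
$$\limsup_{R\to\infty}\P[D(F_R,Q)<\eps]\le\exp(-c/\eps^2),\qquad0<\eps<c.$$
\end{proposition}

The proof applies Proposition \ref{p:obs} to the fields obtained by multiplying groups of the $G_i$ by cube roots of unity. The resulting strings are converted into true vortex lines by the following lemma.

\begin{lemma}\label{l:stab}
Assume {\rm(A1)} and put $\delta=R^{-16}$. With probability $1-O(1/R)$, the field $F_R$ is $R^5$-Lipschitz on $Q$, and
$$D(F_R,Q)\ge{\rm diam}\,X-2\delta$$
for every connected set $X\subset[\frac14,\frac34]^3$ on which $|F_R|\le\delta^2$.
\end{lemma}

\subsection{The four models}

Put $\beta_1=\beta_0/1203$. Let $p$ be any smooth embedding of $Q$ in $S^3$, respectively in $M$.

\begin{proposition}\label{p:adm}
Each of the following families is $\Gamma$-admissible for some $\Gamma$, and in {\rm(a)} the constant $\Gamma$ is absolute:
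\begin{itemize}
\item[\rm(a)] $F_R(x)=\Psi(Rx)$;
\item[\rm(b)] $F_R=Y_\ell\circ p$, with $R=\ell$;
\item[\rm(c)] $F_R=\lambda^{-1}f_\lambda\circ p$, with $R=\lambda$;
\item[\rm(d)] $F_R(x)=\Theta_n\big(Rx/(2\pi\sqrt n)\big)$, with $R=n^{\beta_1}$.
\end{itemize}
\end{proposition}

\section{Proof of the topological obstruction}\label{s:obs}

To prove Proposition \ref{p:obs}, assume that every string of every $q^a$ has size at most $r$. We will lift the colorings to integer-valued functions in a coherent way, and show that this is incompatible with (i). Let $\Cc'=[r+2,\,kr-r-2]^3$.

\subsection{Local lifts}

Let $q$ be one of the colorings. The sides of each $B_\tau$ have length at most $r+2$. Hence $B_\tau\subset\Cc$ whenever $B_\tau$ meets $\Cc'$, and Lemma \ref{l:fill} applies to such strings. On the edges of $\Cc'$, define
\begin{equation}\label{e:w}
w_q:=\theta_q-3\sum_{\tau:\,B_\tau\cap\Cc'\ne\emptyset}b[v_\tau].
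\end{equation}
Every three-colored triangle of $\Cc'$ belongs to exactly one string in the sum, so $dw_q=0$ on $\Cc'$. Also $w_q\equiv dq$ modulo $3$. Therefore there are functions $\Phi^a:\Cc'\cap\Z^3\to\Z$ with
\begin{equation}\label{e:lift}
d\Phi^a=w_{q^a},\qquad\Phi^a\equiv q^a\pmod3.
\end{equation}
We remain free to add a constant in $3\Z$ to each $\Phi^a$.

The construction has two further properties. First, adding $1$ to a coloring changes neither $\theta_q$ nor the strings, so (i) gives
\begin{equation}\label{e:inv}
w_{q^{a+\mathbf1}}=w_{q^a}.
\end{equation}
Second, it is local: {\it if two of our colorings $q,q'$ agree within distance $r+2$ of an endpoint of an edge $e$ of $\Cc'$, then $w_q(e)=w_{q'}(e)$.} Indeed, a string $\tau$ of $q$ contributes to $w_q(e)$ only if $e\subset B_\tau$. In that case $q=q'$ on $B_\tau$, which contains every tetrahedron with a face in $\tau$. So $\tau$ is also a string of $q'$, with the same cochain $v_\tau$. The same is true with $q$ and $q'$ exchanged.

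\subsection{Changing one coordinate}

Call a function on $\Cc'\cap\Z^3$ {\bf sparse} if it vanishes on at least nine tenths of the vertices. Any four sparse functions have a common zero. Write $a\sim a'$ if $a$ and $a'$ differ in exactly one coordinate.

\begin{lemma}\label{l:sparse}
If $a\sim a'$, there is a unique $J(a,a')\in3\Z$ such that $\Phi^{a'}-\Phi^a-J(a,a')$ is sparse.
\end{lemma}
\begin{proof}
Let $i$ be the coordinate in which $a$ and $a'$ differ, and let $T_i^+$ be the set of points within distance $2r\ge r+2$ of $T_i$. It is a union of at most $k^2/1200$ cubes of side $5r$. Each of these is met by at most $36r^2$ lattice lines parallel to a given axis. On the other hand, the number of such lines through $\Cc'$ is $(kr-2r-3)^2\ge0.92\,k^2r^2$.

Choose vertices $x,y$ of $\Cc'$ independently and uniformly, and join them by the axis-parallel path
$$x\to(y_1,x_2,x_3)\to(y_1,y_2,x_3)\to y.$$
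Each of its three segments lies on a lattice line that is uniform among those of its direction. The path therefore meets $T_i^+$ with probability at most
$$\frac{3\cdot36}{0.92\cdot1200}<\frac1{10}.$$
So we can fix $y$ such that the path avoids $T_i^+$ for at least nine tenths of the vertices $x$.

By (ii) and locality, $w_{q^a}=w_{q^{a'}}$ along each of these paths. Thus $\Phi^{a'}-\Phi^a$ has the same value at all these $x$ as at $y$. This value is divisible by $3$, by \eqref{e:lift} and because $y\notin T_i$. Uniqueness holds since two sparse functions have a common zero.
\end{proof}

\subsection{The contradiction}

By uniqueness, $J(a',a)=-J(a,a')$. Consider a cycle of length three or four in the graph $((\Z/3\Z)^m,\sim)$. The sum of the sparse functions of Lemma \ref{l:sparse} along the cycle is constant, equal to minus the sum of the $J$'s. Evaluating at a common zero shows that the $J$'s add up to zero.

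This graph is the $1$-skeleton of a product of $m$ solid triangles, a simply connected complex whose $2$-cells are triangles and squares. Hence $J(a,a')=I(a')-I(a)$ for some function $I$ with values in $3\Z$. After replacing $\Phi^a$ by $\Phi^a-I(a)$, we may assume that
\begin{equation}\label{e:norm}
\Phi^{a'}-\Phi^a\ \text{ is sparse whenever }a\sim a'.
\end{equation}

By \eqref{e:lift}, \eqref{e:inv} and (i), the function $\Phi^{a+\mathbf1}-\Phi^a$ is a constant $\kappa(a)\equiv1\pmod3$. If $a\sim a'$, then
$$\kappa(a')-\kappa(a)=\big(\Phi^{a'+\mathbf1}-\Phi^{a+\mathbf1}\big)-\big(\Phi^{a'}-\Phi^a\big).$$
By \eqref{e:norm}, the right-hand side is a difference of two sparse functions, so it vanishes at some vertex. Since the graph is connected, $\kappa(a)=\kappa$ does not depend on $a$. But adding $\mathbf1$ three times returns to $a$, whence $3\kappa=0$. This contradicts $\kappa\equiv1\pmod3$ and proves Proposition \ref{p:obs}. \qed

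\section{From beams to vortex lines}\label{s:lines}

We prove Proposition \ref{p:lines}. Set $k=\lceil40000\,\Gamma\rceil$, fix $0<\eps\le1/(16k)$, and put
$$t=2\eps,\qquad L=kt\le\tfrac18,\qquad r=\lceil R^{38}\rceil,\qquad\eta=t/r\le R^{-38}.$$
Let $(Q_z)$ be the cubes of the grid $L\Z^3$ that lie in $[\frac14,\frac34]^3$. There are at least $(4L)^{-3}$ of them. We identify each $Q_z$ with $[0,kr]^3$ by a translation and a dilation. Vertices then correspond to points of $\eta\Z^3$, and blocks to cubes of side $t$.

Give a complex number $\zeta\ne0$ the color $j\in\{0,1,2\}$ if $\arg\zeta\in[2\pi j/3,2\pi(j+1)/3)$, and give $0$ the color $0$. Multiplying a nonzero number by $\omega=e^{2\pi i/3}$ adds $1$ to its color. Every complex field on $Q$ thus defines a coloring of each $Q_z$.

Apply (A2) with $\rho=t$ and write $G=\sum_iG_i$. Let $\mathcal E_z$ be the event that the coloring of $Q_z$ defined by $G$ has a string of size larger than $r$.

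\subsection{One cube}

Fix $z$. A cube of side $t$ meets at most $27$ blocks. By the beam property, each $S_i$ therefore meets at most $27\Gamma k\le k^2/1200$ blocks of $Q_z$. Put two indices $i$ in the same class if their beams meet the same set of blocks, and sum the $G_i$ within each class. On $Q_z$ this gives
$$G=H_1+\dots+H_m,\qquad m\le m_0:=2^{k^3}.$$
The fields $H_j$ are independent and circular, and each vanishes on $Q_z$ outside a union $T_j$ of at most $k^2/1200$ blocks.

For $a\in(\Z/3\Z)^m$, let $q^a$ be the coloring defined by $G^a=\sum_j\omega^{a_j}H_j$. Each $G^a$ has the law of $G$ on $Q_z$. For large $R$, conditions (A1) and (A2) show that $G$ has positive variance at every point. So, almost surely, no $G^a$ vanishes at a vertex, and hypothesis (i) of Proposition \ref{p:obs} holds. Hypothesis (ii) holds by construction. Consequently,
\begin{equation}\label{e:one}
\P[\mathcal E_z]\ge3^{-m_0}.
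\end{equation}

\subsection{Many cubes}

The event $\mathcal E_z$ is determined by the values at the vertices of those $G_i$ whose beam meets $Q_z$. Each beam meets at most $27\Gamma/L$ of the cubes $Q_z$. Lemma \ref{l:finner} and \eqref{e:one} yield
\begin{equation}\label{e:many}
\P\Big[\bigcap_z\mathcal E_z^c\Big]\le\big(1-3^{-m_0}\big)^{(4L)^{-3}L/(27\Gamma)}\le\exp(-c/\eps^2),
\end{equation}
where $c>0$ depends only on $\Gamma$. We may also assume $c\le1/(16k)$.

\subsection{Back to the smooth field}

If $F_R(x)$ and $G(x)$ have different colors, then either $|F_R(x)-G(x)|>R^{-115}$, or $F_R(x)$ lies within $R^{-115}$ of one of the three rays bounding the sectors. By (A2) and (A1), these events have probability $O_\eps(R^{-170})$ and $O(R^{-115})$. There are $O_\eps(R^{114})$ vertices in $Q$. Hence $F_R$ and $G$ define the same colorings with probability $1-O_\eps(1/R)$.

Suppose that this is the case, that the event of Lemma \ref{l:stab} occurs, and that some $\mathcal E_z$ occurs. Let $X\subset Q_z$ be the union of the triangles of the corresponding string. It is connected and has diameter larger than $r\eta=2\eps$.

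Let $x$ be a point of one of these triangles. The values of $F_R$ on the triangle lie in the disc of radius $2\eta R^5$ about $F_R(x)$. If $|F_R(x)|>4\eta R^5$, this disc would subtend an angle less than $\pi/3$ at the origin and would contain at most two colors. Therefore $|F_R|\le4\eta R^5\le\delta^2$ on $X$, for $R\ge4$. Lemma \ref{l:stab} now gives $D(F_R,Q)\ge2\eps-2\delta\ge\eps$ for large $R$. Together with \eqref{e:many}, this proves Proposition \ref{p:lines}. \qed

\section{Beam decompositions}\label{s:beams}

We prove the four parts of Proposition \ref{p:adm}. All white noises below are complex and circular.

\subsection{Euclidean waves}

The upper bounds in (A1) follow from \eqref{e:cov}. For $(c_0,c_*)\in\mathbb C\times\mathbb C^3$,
$$\E|c_0\Psi(x)+c_*\cdot\nabla\Psi(x)|^2=\int|c_0+i\,c_*\cdot\xi|^2A^2\,d\sigma.$$
This is positive unless $(c_0,c_*)=0$, because the support of $A$ is not contained in a plane. So (A1) holds.

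For (A2), let $\kappa=\rho/5$. Choose finitely many smooth real functions $\chi_j$ with $\sum_j\chi_j^2=1$ on the support of $A$. We require each $\chi_j$ to be compactly supported in a patch of $\Sigma$ that is a graph of slope at most $\kappa$ over some plane. Then $\Psi$ has the law of a sum of independent fields $\Psi_j$ with spectral measures $\chi_j^2A^2d\sigma$.

Fix $j$ and rotate coordinates so that the patch is $\{(u,\varphi(u))\}$ with $|\nabla\varphi|\le\kappa$. The spectral measure becomes $g(u)^2du$, with $g\in C_c^\infty(\R^2)$. For $x=(x',x_3)$, put
$$K(x',x_3)=\frac1{2\pi}\int_{\R^2}e^{i(x'\cdot u+x_3\varphi(u))}g(u)\,du.$$
By Plancherel's identity, we may realize $\Psi_j$ as
$$\Psi_j(x)=\int_{\R^2}K(x'-y,x_3)\,W_j(dy),$$
where the $W_j$ are independent white noises on $\R^2$.

If $|x'|\ge2\kappa|x_3|$, the gradient of the phase has length at least $|x'|/2$, and all its derivatives are $O_\kappa(|x'|)$. Repeated integration by parts gives $|K(x)|=O_{N,\kappa}(|x'|^{-N})$ in this region, for every $N$. Points of $RQ$ satisfy $|x_3|\le2R$, so
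\begin{equation}\label{e:tail}
\sup_{x\in RQ}\int_{|y-x'|\ge4\kappa R}|K(x'-y,x_3)|^2dy=O_\kappa(R^{-400}).
\end{equation}

Partition $\R^2$ into squares $V$ of side $\kappa R$, with centers $y_V$, and set
$$\widetilde G_{j,V}(x)=\mathbf 1_{\{|x'-y_V|\le5\kappa R\}}\int_VK(x'-y,x_3)\,W_j(dy).$$
These fields are independent and circular, and only finitely many of them are nonzero on $RQ$. The field $x\mapsto\widetilde G_{j,V}(Rx)$ vanishes outside the $\rho$-neighborhood of a straight line. If the indicator vanishes at $x$, then $|y-x'|\ge4\kappa R$ for all $y\in V$. Hence the variance of $\Psi_j(x)-\sum_V\widetilde G_{j,V}(x)$ is bounded by \eqref{e:tail}. Summing over $j$ proves (a).

\subsection{Spherical harmonics}

By rotation invariance, $Y_\ell(x)$ and $\nabla Y_\ell(x)$ are uncorrelated, with covariances $1$ and $\frac13\ell(\ell+2)\,{\rm Id}$. The variances of the covariant derivatives of order $j$ do not depend on $x$, so they are $O(\ell^{2j})$ by elliptic regularity. This gives (A1).

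Let $\mathcal V$ be the manifold of orthonormal pairs $(u,u')$ in $\R^4$, with its invariant probability measure $\nu$. The function $x\mapsto\langle u+iu',x\rangle^\ell$ is a harmonic of degree $\ell$. Its modulus is $\cos^\ell\vartheta$, where $\vartheta$ is the distance from $x$ to the great circle spanned by $u,u'$. We claim that, in law,
\begin{equation}\label{e:sph}
Y_\ell(x)=\sqrt{\ell+1}\int_{\mathcal V}\langle u+iu',x\rangle^\ell\,dW(u,u'),
\end{equation}
where $W$ is a white noise with intensity $\nu$. Indeed, the covariance operator of the right-hand side commutes with $O(4)$. It is thus scalar on the irreducible space of harmonics of degree $\ell$. The pointwise variance is one because $\cos^2\vartheta$ is uniform on $[0,1]$ under $\nu$.

Partition $\mathcal V$ into finitely many Borel sets $\mathcal V_i$, so that all circles coming from $\mathcal V_i$ lie within $\rho/2$ of one great circle $\gamma_i$. Let $G_i$ be the part of \eqref{e:sph} coming from $\mathcal V_i$, multiplied by the indicator of the $\rho$-neighborhood of $\gamma_i$ and composed with $p$. The error in (A2) is at most $(\ell+1)\cos^{2\ell}(\rho/2)$. Lemma \ref{l:geo} completes the proof of (b).

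\subsection{Closed manifolds}

By Lemma \ref{l:weyl}, the sum of $|\partial^\alpha\phi_j(x)|^2$ over $\lambda_j\in(\mu,\mu+1]$ is $O(\mu^{2+2|\alpha|})$. Since $\chi$ is a Schwartz function, the upper bounds in (A1) follow. The same lemma shows that, for a sufficiently large constant $C_0$ and all large $\lambda$,
$$\sum_{\lambda<\lambda_j\le\lambda+C_0}\big|c_0\phi_j(x)+\lambda^{-1}c_*\cdot\nabla\phi_j(x)\big|^2\ge\lambda^2\big(|c_0|^2+|c_*|^2\big).$$
As $\chi$ does not vanish on $[0,C_0]$, we obtain (A1).

For (A2) we use the semiclassical calculus, as presented in \cite[Chapters 11, 14 and 15]{Zw}. Put $h=1/\lambda$ and $P=\sqrt{-\Delta}$, and let $\widehat\chi$ be supported in $[-T,T]$. Choose real symbols $s_0,\dots,s_m$ on $T^*M$ with $\sum s_i^2=1$, such that $s_0$ vanishes near the unit cosphere bundle. For $i\ge1$, take $s_i$ with compact support near a unit covector. The support can be taken so small that the unit-speed geodesics issued from it stay, for $|t|\le T$, within $\rho/2$ of one geodesic segment $\gamma_i$ of length $2T$.

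The operator $E=\sum_i{\rm Op}_h(s_i){\rm Op}_h(s_i)^*-I$ is self-adjoint, and is $h$ times a pseudodifferential operator of order zero. For small $h$, define
$$O_i=(I+E)^{-1/2}\,{\rm Op}_h(s_i),\qquad\text{so that}\qquad\sum_iO_iO_i^*=I.$$
By the binomial series, $O_i$ is a pseudodifferential operator microsupported in ${\rm supp}\,s_i$, up to an error $O(h^N)$ on $L^2$ with $N$ arbitrary. With independent white noises $W_i$ on $M$, we have in law
$$f_\lambda=\sum_{i=0}^m\chi(P-\lambda)O_iW_i.$$

Let $\psi_0=1$. For $i\ge1$, let $\psi_i$ be a smooth function equal to $0$ within distance $2\rho/3$ of $\gamma_i$ and to $1$ beyond distance $\rho$. Then
\begin{equation}\label{e:micro}
\|\psi_i\,\chi(P-\lambda)O_i\|_{L^2\to L^2}=O(h^\infty),\qquad0\le i\le m.
\end{equation}
For $i=0$, this holds because $\chi(P-\lambda)$ is $O(h^\infty)$ microlocally away from the unit cosphere bundle. For $i\ge1$, it follows from Egorov's theorem and the formula
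$$\chi(P-\lambda)=\frac1{2\pi}\int_{-T}^T\widehat\chi(t)\,e^{it(P-\lambda)}dt.$$

The operators in \eqref{e:micro} are also $O(h^{-4})$ from $L^2$ to $H^4$. By interpolation, they are $O(h^\infty)$ from $L^2$ to $H^2\subset C^0(M)$. Hence $\psi_i\,\chi(P-\lambda)O_iW_i$ has pointwise variance $O(h^\infty)$, uniformly on $M$. For $i\ge1$, let $G_i$ be $\lambda^{-1}\chi(P-\lambda)O_iW_i$, multiplied by the indicator of the $\rho$-neighborhood of $\gamma_i$ and composed with $p$. In view of Lemma \ref{l:geo}, these fields satisfy (A2), and (c) follows.

\subsection{Arithmetic waves}

The field $x\mapsto\Theta_n(x/(2\pi\sqrt n))$ has spectral measure $\mu_n$. Because $\Lambda_n$ is invariant under signed permutations of the coordinates, its value and gradient have covariance ${\rm diag}(1,\frac13,\frac13,\frac13)$. Its derivatives have variance at most one. This gives (A1).

Let $\varphi$ be a $1$-Lipschitz function on $S^2$, normalized so that $|\varphi|\le2$. Replacing $\varphi$ by its averages over caps of radius $t$ changes it by $O(t)$. By Fubini's theorem and Lemma \ref{l:duke},
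$$\int\varphi\,d(\mu_n-\mu_\infty)=O\big(t+t^{-2}n^{-\beta_0}\big).$$
Take $t=n^{-\beta_0/3}$. Kantorovich duality then provides a coupling $\Pi$ of $\mu_n$ and $\mu_\infty$ with
$$\int|\xi-\xi'|\,d\Pi=O(n^{-\beta_0/3})=O(R^{-401}).$$

Let $W$ be a white noise on $S^2\times S^2$ with intensity $\Pi$. The fields $\int e^{i\langle x,\xi\rangle}dW$ and $\int e^{i\langle x,\xi'\rangle}dW$ are copies of the rescaled arithmetic wave and of Berry's wave. The variance of their difference at $x\in RQ$ is at most
$$2|x|\int|\xi-\xi'|\,d\Pi=O(R^{-400}).$$
Thus (A2) is inherited from (a), which proves (d). \qed

\section{End of the proofs}\label{s:end}

\subsection{Proof of Theorem \ref{t:main}}

The constant $c$ may decrease from one step to the next. Part 1 is Proposition \ref{p:lines} combined with Proposition \ref{p:adm}(a).

For Part 2, fix an absolute $\eps$ allowed in Part 1 and take $R=5s/\eps$. For large $s$, with probability bounded below by an absolute constant, the cube $[0,R]^3$ meets a vortex line of diameter at least $5s$. Cover this cube by an absolute number of balls of radius $s$. The line meets one of them, and it cannot be contained in the concentric ball of radius $2s$. Stationarity and the union bound give the claim.

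On the event in Part 2, the crossing line has diameter at least $s$ and has length at least $s$ inside $\{|x|\le2s\}$. By stationarity, $\frac{32}3\pi s^3\mathcal L(s)\ge cs$. This is Part 3.

Part 4 follows from Proposition \ref{p:lines} and Proposition \ref{p:adm}(b),(c), by choosing an embedding $p$ with $p(Q)\subset U$.

For Part 5, note that $R/\sqrt n\to0$ in Proposition \ref{p:adm}(d), so the corresponding cube embeds isometrically in $\T^3$ for large $n$. For every small $\eps>0$, Proposition \ref{p:lines} gives
$$\limsup_{n\to\infty}\P\Big[D(\Theta_n,\T^3)<\frac{\eps}{2\pi}\,n^{\beta_1-1/2}\Big]\le e^{-c/\eps^2}.$$
Letting $\eps\to0$ proves the claim for any $\beta\in(0,\beta_1)$. \qed

\subsection{Proof of Theorem \ref{t:tri}}

Consider the linear map sending $e_1,e_2,e_3$ to $\frac12(-1,1,1)$, $\frac12(1,-1,1)$, $\frac12(1,1,-1)$. It carries the triangulation of Section \ref{ss:strings} onto the triangulation dual to the tiling by truncated octahedra. Tricolor edges correspond to three-colored triangles, and tricolor paths to strings.

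Let $q$ be a uniform coloring of $[0,100r]^3$, with $r\ge2$. Partition the vertices into $m=10^6$ sets $V_i$, with $V_i$ contained in the $i$-th block, and put $q^a=q+a_i$ on $V_i$. Each $q^a$ is uniform, and the hypotheses of Proposition \ref{p:obs} hold with $k=100$ and $T_i$ equal to the $i$-th block. So $q$ has a string of size larger than $r$ with probability at least $3^{-10^6}$.

Given $n\ge1$, take $r$ to be a sufficiently large fixed multiple of $n$. Such a string then yields a tricolor path of diameter at least $n$, meeting a region covered by a bounded number of $\Z^3$-translates of $[0,n]^3$. Translation invariance and the union bound finish the proof. \qed

\section{Some technical computations}\label{s:tech}

\begin{proof}[Proof of Lemma \ref{l:stab}]
Write $F=F_R$ and regard it as a map into $\R^2$. Let $\mathsf J(x)$ be its $2\times3$ Jacobian matrix, and let $\varsigma(\mathsf J)$ denote the smaller singular value. By (A1), $\E\|F\|_{H^4(Q)}^2=O(R^8)$. The embedding $H^4(Q)\subset C^2(Q)$ and Markov's inequality show that $F$ and $\mathsf J$ are $R^5$-Lipschitz with probability $1-O(R^{-2})$.

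We next show that, with probability $1-O(1/R)$,
\begin{equation}\label{e:trans}
\varsigma(\mathsf J(x))>\delta\quad\text{for all }x\in Q\text{ with }|F(x)|\le\delta.
\end{equation}
Take a $\delta R^{-5}$-net of $Q$ with $O(R^{63})$ points. If the Lipschitz bounds hold and \eqref{e:trans} fails, then some point $x$ of the net has $|F(x)|\le2\delta$ and $\varsigma(R^{-1}\mathsf J(x))\le2\delta$. The second inequality implies that one row of $R^{-1}\mathsf J(x)$ lies within $3\delta$ of the line in $\R^3$ spanned by the other.

By (A1), the density of $(F(x),R^{-1}\mathsf J(x))\in\R^8$ is at most a constant times a fixed isotropic Gaussian density. Under the latter, the conditions on $F(x)$ and on the rows are independent, and each has probability $O(\delta^2)$. The union bound over the net gives $O(R^{63}\delta^4)=O(1/R)$, as claimed.

Now assume \eqref{e:trans}, and let $X$ be as in the statement. For $x_0\in X$, solve
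$$\dot x_t=-\mathsf J^{\top}\big(\mathsf J\mathsf J^{\top}\big)^{-1}F\,\Big|_{x_t}.$$
Along the solution, $F(x_t)=e^{-t}F(x_0)$. Hence \eqref{e:trans} applies at all times and gives $|\dot x_t|\le\delta e^{-t}$. In particular, the solution exists for all $t\ge0$ and stays in $Q$ when $\delta<1/4$. As $t\to\infty$, it converges, uniformly in $x_0$, to a zero of $F$ within distance $\delta$ of $x_0$. The limit map is continuous. It therefore sends $X$ onto a connected subset of $F^{-1}(0)\cap Q$ of diameter at least ${\rm diam}\,X-2\delta$.
\end{proof}

\end{document}
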